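\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Weak Landau--Lifshitz--Gilbert flows on surfaces]{Energy identity modulo bubbles and H\"older continuity for weak solutions of the Landau--Lifshitz--Gilbert equation on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{quote}
\footnotesize
\textsc{Abstract.}
We prove that every finite energy weak solution of the Landau--Lifshitz--Gilbert equation, or of the harmonic map flow into $S^2$, on a closed surface satisfies the energy identity modulo $4\pi$ at every time, and is H\"older continuous in space at every positive time. No energy inequality is assumed. The energy identity extends to homogeneous targets whose harmonic spheres have quantised energy.
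\end{quote}

\section{Introduction}

Let $M$ be a closed Riemannian surface and $N\subset\R^l$ a closed submanifold with second fundamental form $A$. For $u\in H^1(M,N)$ we write
\[
e(u)=\tfrac12|\nabla u|^2,\qquad E(u)=\int_Me(u),\qquad \tau(u)=\Delta u-A(u)(\nabla u,\nabla u)
\]
for the energy density, the Dirichlet energy and the tension field. For the unit sphere $N=S^2$, the Landau--Lifshitz--Gilbert equation is
\begin{equation}\label{llg}
\alpha\,\partial_tu+\beta\,u\times\partial_tu=\tau(u)+f,\qquad \alpha>0,\quad\beta\in\R .
\end{equation}
The term $f\in L^\infty(0,T;L^2(M,\R^3))$ accounts for lower order effects such as anisotropy or an applied field. The case $\beta=0$, $f=0$ is the harmonic map flow. A \emph{weak solution} is a distributional solution with
\begin{equation}\label{class}
u\in L^\infty(0,T;H^1(M,N)),\qquad \partial_tu\in L^2(M\times(0,T)).
\end{equation}
We always take the representative in $C([0,T];L^2)$. Then $u(t)\in H^1(M,N)$ for every $t$, and $\sup_tE(u(t))<\infty$.

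Weak solutions exist for all initial data of finite energy \cite{AS,GH,St}. Those constructed by Struwe \cite{St} and by Guo and Hong \cite{GH} are smooth away from finitely many points, at which harmonic spheres bubble off, and such points do occur \cite{CDY,WZZ}. Freire \cite{Fr} proved that Struwe's solution is the only weak harmonic map flow with non-increasing energy; see Harpes \cite{Ha} for the Landau--Lifshitz flow. Rupflin \cite{Ru} allowed small upward jumps of an energy of locally finite variation. However, there are other weak solutions. Bertsch, Dal Passo and van der Hout \cite{BDH} and Topping \cite{T1} found flows in which a bubble emerges from a point and the energy jumps up. Nothing in \eqref{class} limits the number of such events.

This leaves two questions about a general weak solution. The first is what remains of the energy identity. The second is whether $u(t)$ is continuous for every $t>0$, and not merely for almost every $t$.

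The second question is delicate even at the first singular time of a smooth flow, where it was studied by Qing \cite{Qi}. Topping \cite{T2} found a smooth target for which the limit map is discontinuous, and conjectured that this cannot happen for analytic targets. He also showed that the limit is H\"older continuous if the energy is H\"older continuous in time \cite{T3}. Song and Waldron \cite{SW} proved H\"older continuity for almost holomorphic flows. He, Li and Song \cite{HLS} refined their result, and describe an extension of it to the Landau--Lifshitz flow due to Li and Song. Waldron \cite{W2} proved continuity, with a logarithmic modulus, for all smooth harmonic map flows from $\R^2$ to $S^2$. Rupflin, Waldron and Woodward \cite{RWW} treated analytic targets when a single bubble forms at the point. All these results concern flows that are smooth before the time in question, and they use a local energy inequality or Struwe's monotonicity formula. Neither is available for a general weak solution.

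We answer both questions. The first answer does not use the particular form of \eqref{llg}. Call $u$ an \emph{admissible curve} if it satisfies \eqref{class} and $\tau(u)\in L^2(M\times(0,T))$. Every weak solution of \eqref{llg} is admissible.

\begin{theorem}[Energy identity modulo bubbles]\label{thm:energy}
Let $N$ be a closed homogeneous Riemannian manifold. Suppose there is $\kappa>0$ such that every harmonic map $S^2\to N$ has energy in $\kappa\Z$. Then every admissible curve satisfies
\[
E(u(t))-E(u(0))+\int_0^t\!\!\int_M\langle\tau(u),\partial_tu\rangle\in\kappa\Z\qquad\text{for all }t\in[0,T].
\]
In particular, every weak solution of \eqref{llg} satisfies
\[
E(u(t))-E(u(0))+\int_0^t\!\!\int_M\big(\alpha|\partial_tu|^2-\langle f,\partial_tu\rangle\big)\in4\pi\Z\qquad\text{for all }t\in[0,T].
\]
\end{theorem}

The hypothesis holds for all unit spheres $S^n$ with $\kappa=4\pi$ \cite{Ba}. It also holds for the unitary groups \cite{Va}, and hence for the complex Grassmannians, which are totally geodesic in them. For these targets the energy balance of a weak solution can therefore fail only by whole quanta. The defect has no diffuse part and no Cantor part.

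\begin{theorem}[H\"older continuity at every time]\label{thm:holder}
Let $u$ be a weak solution of \eqref{llg} with $\sup_tE(u(t))\le\Lambda$. There is $\gamma\in(0,1)$, depending only on $M,\Lambda,\alpha,\beta$, such that for every $t_0\in(0,T]$ there is a constant $C_*$ with
\[
\int_{t_0-h}^{t_0}\int_M|\partial_tu|^2\le C_*h^\gamma,\qquad
\int_{B_r(x)}|\nabla u(t_0)|^2\le C_*r^{2\gamma}
\]
for all $0<h\le t_0$, $x\in M$ and $r>0$. In particular $u(t_0)\in C^{0,\gamma}(M,S^2)$.
\end{theorem}

\begin{corollary}[Scale of bubbles]\label{cor:scale}
In Theorem \ref{thm:holder}, let $t_k\uparrow t_0$, $x_k\in M$ and $\lambda_k\to0$. If the rescalings of $u(t_k)$ by $\lambda_k$ about $x_k$ converge in $L^2_{\rm loc}(\R^2)$ to a non-constant map, then $\lambda_k=O\big((t_0-t_k)^{(1+\gamma)/2}\big)$.
\end{corollary}

\begin{remark}
No assumption is made on the number or orientation of the bubbles. Because bubbling occurs, $C_*$ cannot be locally bounded in $t_0$ in general. We do not claim that $\gamma$ is optimal.
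\end{remark}

The proof of Theorem \ref{thm:energy} rests on H\'elein's conservation law for homogeneous targets \cite{He}. We use it in an equivariant embedding, as Bayer and Roberts do \cite{BR}, so that the currents are given by constant antisymmetric matrices. The difference of the currents of two maps is then a gradient, up to an error controlled by their $L^2$ distance, whatever bubbles they carry. In Section \ref{sec:law} this lets us compare the energies at two times. In Section \ref{sec:energy} a Baire category argument gives the identity. Section \ref{sec:loj} proves a \L ojasiewicz type inequality for pairs of maps into $S^2$, and Section \ref{sec:holder} combines it with Theorem \ref{thm:energy} to prove Theorem \ref{thm:holder}.

\section{The conservation law and an energy estimate}\label{sec:law}

We write $\|\cdot\|$ for the norm of $L^2(M)$. Maps into $N$ have energy at most $\Lambda$, and $C$ denotes a constant depending only on $M,N,\Lambda$, unless stated otherwise. We first recall the elliptic regularity theory.

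\begin{lemma}[\cite{ST}, {\cite[Lemma 2.1]{DT}}]\label{lem:eps}
If $w\in H^1(M,N)$ and $\tau(w)\in L^2$, then $w\in H^2$. There are $\varepsilon_0,r_M>0$ such that, if also $r\le r_M$ and $\int_{B_{2r}(x)}e(w)\le\varepsilon_0$, then
\[
r\|\nabla^2w\|_{L^2(B_r(x))}\le C\big(\|\nabla w\|_{L^2(B_{2r}(x))}+r\|\tau(w)\|_{L^2(B_{2r}(x))}\big).
\]
\end{lemma}

So an admissible curve has $u(t)\in H^2$ for almost every $t$. We call these times \emph{good}. Since $N$ is bounded, an integration by parts also gives
\begin{equation}\label{GN}
\|\nabla w\|_{L^4}^2\le C\|\nabla^2w\|\qquad\text{for }w\in H^2(M,N).
\end{equation}

Let $N$ be homogeneous. The statement of Theorem \ref{thm:energy} is intrinsic, so by Moore's theorem \cite{Mo} we may assume that every isometry of $N$ is the restriction of an orthogonal map of $\R^l$. Then there are constant antisymmetric matrices $\eta_1,\dots,\eta_I$ such that the vectors $\eta_ip$ span $T_pN$ for every $p\in N$, see \cite[Lemma 2.1]{BR}. For $p,q\in N$ put
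\[
m(p,q)=\big(\langle p,\eta_iq\rangle\big)_{i=1}^I=\big(\langle p-q,\eta_iq\rangle\big)_{i=1}^I .
\]
This controls the component of $p-q$ tangent to $N$ at $q$. The normal component is $O(|p-q|^2)$, so
\begin{equation}\label{m}
|m(p,q)|\le C|p-q|,\qquad |p-q|\le C|m(p,q)|+C|p-q|^2 .
\end{equation}
For $U\in H^1(M,N)$ define the current $X(U)=(\langle\nabla U,\eta_iU\rangle)_{i=1}^I$.

\begin{lemma}[Conservation law]\label{lem:law}
If $\tau(U)\in L^2$, then
\[
\Div X(U)=\mu(U):=\big(\langle\tau(U),\eta_iU\rangle\big)_{i=1}^I .
\]
For all $U,V\in H^1(M,N)$ we have $X(U)-X(V)=\nabla m(U,V)+Q(U,V)$, where
\[
|Q(U,V)|\le C|U-V|\,(|\nabla U|+|\nabla V|).
\]
\end{lemma}

\begin{proof}
The first claim holds because $\eta_iU$ is tangent and $\langle\nabla U,\eta_i\nabla U\rangle=0$. For the second, antisymmetry of $\eta=\eta_i$ gives
\[
\langle\nabla U,\eta U\rangle-\langle\nabla V,\eta V\rangle=\nabla\langle U,\eta V\rangle+\langle\nabla(U+V),\eta(U-V)\rangle.\qedhere
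\]
\end{proof}

We regularise maps by the Moreau--Yosida approximation, as in the theory of minimising movements \cite{AGS}. For $v\in H^1(M,N)$ and $h>0$ let
\[
F_h(v)=\min_{w\in H^1(M,N)}\Big(E(w)+\frac{\|w-v\|^2}{2h}\Big).
\]
Choose a minimiser $v_h$ and put $a_v(h)=\|v_h-v\|/\sqrt h$. Then
\begin{equation}\label{MY}
E(v_h)+\tfrac12a_v(h)^2=F_h(v)\le E(v),\qquad \tau(v_h)=h^{-1}(v_h-v)^\top,
\end{equation}
where $\top$ is the projection to $T_{v_h}N$. If $v\to v_*$ in $H^1$ and $h\to0$, then $v_h\to v_*$ in $L^2$ and $\limsup E(v_h)\le E(v_*)$. By lower semicontinuity,
\begin{equation}\label{MYconv}
v_h\to v_*\text{ in }H^1,\qquad a_v(h)\to0,\qquad F_h(v)\to E(v_*).
\end{equation}

In the next lemma the map $U$ may be arbitrarily concentrated.

\begin{lemma}\label{lem:res}
There are $\theta\in(0,\frac14]$ and $C$, depending only on $M,N,\Lambda$, with the following property. For each $v_*\in H^1(M,N)$ there are $\sigma\in(0,1]$ and $K\ge1$ such that, if $\|v-v_*\|_{H^1}\le\sigma$ and $h\le\sigma$, then
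\begin{equation}\label{H2}
\sqrt h\,\|\nabla^2v_h\|\le C\big(a_v(h)+K\sqrt h\big),
\end{equation}
and for every $U\in H^2(M,N)$ with $E(U)\le\Lambda$,
\begin{equation}\label{rec}
a_v(h)\le\tfrac12a_v(\theta^2h)+C\Big(\frac{\|U-v\|}{\sqrt h}+\sqrt h\,\|\tau(U)\|+K\sqrt h\Big).
\end{equation}
\end{lemma}

\begin{proof}
The constants $\theta$ and $\delta\in(0,\sqrt{\varepsilon_0})$ are fixed at the end, and until then $C$ is independent of them. Choose $r\le\min(r_M,1)$ with $\|\nabla v_*\|_{L^2(B_r(x))}\le\delta/2$ for all $x$, and put $K=1/r$. By \eqref{MYconv} we can choose $\sigma\le r^2$ so that $v$ and all $v_h$ with $h\le\sigma$ lie within $\delta/2$ of $v_*$ in $H^1$. Lemma \ref{lem:eps} on discs of radius $r/2$ and \eqref{MY} give \eqref{H2}.

Write $\ell=\sqrt h$, $h'=\theta^2h$, $a=a_v(h)$, $a'=a_v(h')$ and $m=m(v_h,v)$. By \eqref{MY} and antisymmetry, $\mu(v_h)=m/h$. Apply Lemma \ref{lem:law} to the pairs $(v_h,v)$ and $(U,v)$, subtract, and take the divergence. We obtain the constant coefficient equation
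\begin{equation}\label{linear}
(h^{-1}-\Delta)m=\mu(U)-\Delta m(U,v)+\Div\big(Q(v_h,v)-Q(U,v)\big).
\end{equation}

Let $\Pi$ be the orthogonal projection onto the eigenspaces of $-\Delta$ with eigenvalue at most $1/h'$. Put $\xi=(h^{-1}-\Delta)^{-1}\Pi m$. The spectral theorem gives
\[
h^{-1}\|\xi\|+\ell^{-1}\|\nabla\xi\|+\|\Delta\xi\|+\theta\ell\|\nabla\Delta\xi\|\le4\|\Pi m\| .
\]
Cover $M$ by discs $B$ of radius $\ell$ with bounded overlap. By the Sobolev inequality on each disc and elliptic estimates on $M$,
\[
\sum_B\sup_B|\nabla\xi|^2\le C\big(h^{-1}\|\nabla\xi\|^2+\|\nabla^2\xi\|^2+h\|\nabla^3\xi\|^2\big)\le C\theta^{-2}\|\Pi m\|^2 .
\]
On each $B$ the $L^2$ norms of $\nabla v$ and $\nabla v_h$ are at most $\delta$, and that of $\nabla U$ is at most $\sqrt{2\Lambda}$. The Cauchy--Schwarz inequality therefore gives
\[
\int_M\big(|Q(v_h,v)|+|Q(U,v)|\big)|\nabla\xi|\le C\theta^{-1}\big(\delta\ell a+\|U-v\|\big)\|\Pi m\| .
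\]
Testing \eqref{linear} with $\xi$, we conclude that
\begin{equation}\label{low}
\|\Pi m\|\le C\theta^{-1}\big(\delta\ell a+\|U-v\|+h\|\tau(U)\|\big).
\end{equation}

For the high frequencies, note that $\|m-m(v_h,v_{h'})\|\le C\theta\ell a'$. By \eqref{GN} we have $\|\Delta m(v_h,v_{h'})\|\le C(\|\nabla^2v_h\|+\|\nabla^2v_{h'}\|)$. Hence \eqref{H2} gives
\begin{equation}\label{high}
\begin{aligned}
\|(1-\Pi)m\|&\le h'\|\Delta m(v_h,v_{h'})\|+C\theta\ell a'\\
&\le C\ell\,(\theta^2a+\theta a'+K\ell).
\end{aligned}
\end{equation}

Finally $\|v_h-v\|_{L^4}^2\le C\|v_h-v\|\,\|v_h-v\|_{H^1}\le C\delta\ell a$, so \eqref{m} gives $\ell a\le C\|m\|+C\delta\ell a$. With \eqref{low} and \eqref{high} this yields
\[
a\le C_1(\theta^2+\delta/\theta)\,a+C_1\theta a'+C_1\theta^{-1}\big(\|U-v\|/\ell+\ell\|\tau(U)\|+K\ell\big).
\]
Choose $\theta\le\frac14$ with $C_1\theta\le\frac14$, and then $\delta\le\theta/(4C_1)$. This proves \eqref{rec}.
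\end{proof}

We now apply this along an admissible curve $u$. Fix $v_*$, $\sigma$ and $K$ as above, noting that $K$ may be increased freely. Put
\[
g(s)=K^2+\|\partial_tu(s)\|^2+\|\tau(u(s))\|^2,\qquad g\in L^1(0,T).
\]
Given $t\in(0,T]$ and $0<h_0\le\min(\sigma,t)$, define for $j\ge0$
\begin{equation}\label{scales}
h_j=\theta^{2j}h_0,\quad \ell_j=\sqrt{h_j},\quad b_j=\Big(\int_{t-h_j}^{t-h_{j+1}}g\Big)^{1/2},\quad c_j=\sum_{i\ge j}2^{j-i}b_i .
\end{equation}

\begin{lemma}\label{lem:curve}
Let $v=u(t)$ satisfy $\|v-v_*\|_{H^1}\le\sigma$. There are good times $s_j\in(t-h_j,t-h_{j+1})$ such that
\begin{equation}\label{allbounds}
a_v(h_j)+\ell_j\|\nabla^2v_{h_j}\|+\frac{\|u(s_j)-v\|}{\ell_j}+\ell_j\|\tau(u(s_j))\|+K\ell_j\le Cc_j .
\end{equation}
Moreover
\begin{equation}\label{defect}
a_v(h_0)^2+E(v)-F_{h_0}(v)\le C\int_{t-h_0}^tg .
\end{equation}
\end{lemma}

\begin{proof}
Choose $s_j$ with $h_jg(s_j)\le2b_j^2$. Integrating $\partial_tu$ from $s_j$ to $t$ gives $\|u(s_j)-v\|\le\sum_{i\ge j}\ell_ib_i$. So \eqref{rec} with $U=u(s_j)$ gives
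\[
a_v(h_j)\le\tfrac12a_v(h_{j+1})+C\sum_{i\ge j}\theta^{i-j}b_i .
\]
Since $a_v$ is bounded and $\theta\le\frac14$, iteration gives $a_v(h_j)\le Cc_j$. Together with \eqref{H2} this proves \eqref{allbounds}.

Using $v_{h_j}$ as a competitor, $F_{h_{j+1}}(v)-F_{h_j}(v)\le\theta^{-2}a_v(h_j)^2$. Sum over $j$ and use \eqref{MYconv}. Since $\sum c_j^2\le4\sum b_j^2$ by Young's inequality, we get \eqref{defect}.
\end{proof}

\begin{proposition}\label{prop:two}
Let $0<t<t'\le T$ and $h=t'-t\le\min(\sigma,t)$. If $u(t)$ and $u(t')$ both lie within $\sigma$ of $v_*$ in $H^1$, then
\[
|E(u(t))-E(u(t'))|\le C\int_{t-h}^{t+h}g .
\]
\end{proposition}

\begin{proof}
Let $v=u(t)$ and $v'=u(t')$. Using $v'_h$ as a competitor,
\[
F_h(v)\le E(v')+a_{v'}(h)^2+h^{-1}\|v-v'\|^2 .
\]
The last term is at most $\int_t^{t'}g$. Applying \eqref{defect} at both times with $h_0=h$ bounds $E(v)-E(v')$ from above. Exchanging $v$ and $v'$ gives the other bound.
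\end{proof}

Nothing is assumed here about $u(s)$ for $t<s<t'$.

\section{Energy identity for weak solutions}\label{sec:energy}

We use the bubbling theorem in the following form, where $D_r\subset\R^2$ is the disc of radius $r$ about the origin.

\begin{theorem}[\cite{DT,QT,LW}]\label{thm:bubble}
Let $U_k\in H^2(D_2,N)$ have bounded energy and $\|\tau(U_k)\|_{L^2(D_2)}\to0$. Suppose that $U_k$ converges to a constant in $L^2(D_2)$ and uniformly on $D_2\setminus D_1$. After passing to a subsequence, there are finitely many non-constant harmonic maps $\omega_i:\R^2\cup\{\infty\}\to N$, points $y_{i,k}$, scales $\lambda_{i,k}\to0$ and finite sets $S_i\subset\R^2$ as follows. Put
\[
U_{i,k}(y)=U_k(y_{i,k}+\lambda_{i,k}y),\qquad \Omega_i^R=D_R\setminus\bigcup_{s\in S_i}\big(s+\overline D_{1/R}\big).
\]
\begin{enumerate}
\item[(a)] $U_{i,k}\rightharpoonup\omega_i$ in $H^2(\Omega_i^R)$ for every $R$, and $\int_{D_{3/2}}e(U_k)\to\sum_iE(\omega_i)$.
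\item[(b)] There is a finite set $P\subset N$ with this property. Given $\varepsilon>0$, for $R$ large and then $k$ large, the regions $y_{i,k}+\lambda_{i,k}\Omega_i^R$ have disjoint closures in $D_{3/2}$, and $U_k$ maps the rest of $D_{3/2}$ into the $\varepsilon$-neighbourhood of $P$.
\end{enumerate}
\end{theorem}

Part (b) is the no-neck property. We apply the theorem on small discs $B_{5\rho}(x)\subset M$, in isothermal coordinates normalised at $x$ and rescaled by $2\rho$. For small $\rho$ the image of $B_{5\rho}(x)$ contains $D_2$, and that of $B_\rho(x)$ lies in $D_1$. The energy is unchanged, and the $L^2$ norm of the tension is multiplied by a factor comparable to $\rho$. The next lemma provides the discs.

\begin{lemma}\label{lem:cover}
Let $\ell>0$ be small and let $U,V\in H^2(M,N)$ satisfy
\[
\|U-V\|\le\ell,\qquad \ell\|\tau(U)\|\le1,\qquad \ell\|\nabla^2V\|\le1 .
\]
Then there are $\rho\in[\ell,C\ell]$ and at most $\Lambda/\varepsilon_0$ points $x_p$ such that the discs $B_{10\rho}(x_p)$ are disjoint and, with $\Omega=M\setminus\bigcup_pB_\rho(x_p)$,
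\[
\|\nabla(U-V)\|_{L^2(\Omega)}^2+\|U-V\|_{L^\infty(\Omega)}^2\le C\ell^{-1}\|U-V\| .
\]
\end{lemma}

\begin{proof}
Call $x$ bad if $\int_{B_{2\ell}(x)}e(U)>\varepsilon_0$. Take a maximal disjoint family of discs $B_{2\ell}(x_p)$ with bad centres, and put $\rho=4\ell$. Then the discs $B_\rho(x_p)$ cover all bad points. Whenever two centres are closer than $20\rho$, discard one of them and multiply $\rho$ by $21$. This preserves the covering and stops after at most $\Lambda/\varepsilon_0$ steps.

Cover $\Omega$ by discs $B$ of radius $\ell$, centred in $\Omega$, whose doubles have bounded overlap. For $y=U-V$, Lemma \ref{lem:eps} gives $\sum_B\|\nabla^2y\|_{L^2(B)}^2\le C\ell^{-2}$. By the Gagliardo--Nirenberg inequalities,
\[
\|\nabla y\|_{L^2(B)}^2+\|y\|_{L^\infty(B)}^2\le C\|y\|_{L^2(B)}\big(\|\nabla^2y\|_{L^2(B)}+\ell^{-2}\|y\|_{L^2(B)}\big).
\]
Sum over $B$ and apply the Cauchy--Schwarz inequality.
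\end{proof}

We also record the Sobolev inequality
\begin{equation}\label{osc}
\osc_{B_{10\rho}(x)}V\le C\big(\|\nabla V\|_{L^2(B_{10\rho}(x))}+\rho\|\nabla^2V\|\big).
\end{equation}

\begin{lemma}\label{lem:ends}
In the setting of Theorem \ref{thm:energy}, every $t\in(0,T]$ is the limit of times $s_k<t$ with
\[
\dist\big(E(u(s_k))-E(u(t)),\kappa\Z\big)\to0 .
\]
The same holds with $s_k>t$ for $t\in[0,T)$.
\end{lemma}

\begin{proof}
The second statement follows from the first by reversing time. Apply Lemma \ref{lem:curve} with $v_*=v=u(t)$. Since $c_k\to0$, the maps $U_k=u(s_k)$ and $V_k=v_{h_k}$ satisfy
\[
\ell_k^{-1}\|U_k-V_k\|+\ell_k\|\tau(U_k)\|+\ell_k\|\nabla^2V_k\|\to0 .
\]
Also $V_k\to v$ in $H^1$. Take the discs of Lemma \ref{lem:cover} and pass to a subsequence along which their number is constant. By \eqref{osc} the oscillation of $V_k$ on each disc tends to zero. So, for a further subsequence, Theorem \ref{thm:bubble} applies to $U_k$ on each disc, and the energy of $U_k$ on each rescaled copy of $D_{3/2}$ tends to an element of $\kappa\Z$. Outside these copies $\nabla(U_k-V_k)\to0$ in $L^2$. The area of the copies tends to zero, so the energy of $U_k$ outside them tends to $E(v)$.
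\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:energy}]
Put
\[
G(t)=E(u(t))+\int_0^t\!\!\int_M\langle\tau(u),\partial_tu\rangle .
\]
Let $\mathcal O\subset(0,T)$ be the open set of times near which $G$ is constant modulo $\kappa$, and let $\mathcal S=(0,T)\setminus\mathcal O$. By Lemma \ref{lem:ends}, $G$ is constant modulo $\kappa$ on the \emph{closure} of each component of $\mathcal O$. It therefore suffices to show that $\mathcal S$ is empty. Suppose it is not.

The map $t\mapsto u(t)\in H^1(M,\R^l)$ is the pointwise limit of its spectral truncations, which are continuous. By Baire's theorem its restriction to the locally compact set $\mathcal S$ has a point of continuity $t_*$. Let $\sigma$ and $K$ be given by Lemma \ref{lem:res} for $v_*=u(t_*)$. Choose an open interval $\mathcal I\subset(t_*/2,T)$ containing $t_*$, of length less than $\min(\sigma,t_*/2)$, such that
\[
\sup_{t\in\mathcal S\cap\mathcal I}\|u(t)-v_*\|_{H^1}\le\sigma,\qquad \osc_{\mathcal S\cap\mathcal I}G<\kappa .
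\]
We claim that $G$ is constant on $\mathcal S\cap\mathcal I$.

Let $t_1<t_2$ lie in $\mathcal S\cap\mathcal I$. The values of $G$ at the two ends of a component of $[t_1,t_2]\setminus\mathcal S$ agree modulo $\kappa$ and differ by less than $\kappa$, so they are equal. Define $\tilde G$ on $[t_1,t_2]$ to be $G$ on $\mathcal S$, and this common value on each such component. If $[s,s+h]\subset[t_1,t_2]$ misses $\mathcal S$, then $\tilde G(s+h)=\tilde G(s)$. Otherwise, apply Proposition \ref{prop:two} to the first and last points of $\mathcal S$ in $[s,s+h]$. In both cases
\[
|\tilde G(s+h)-\tilde G(s)|\le C\int_{s-h}^{s+h}g .
\]
Thus $\tilde G$ is continuous, and its difference quotients are dominated by a family that converges in $L^1$. Hence $\tilde G$ is absolutely continuous.

Clearly $\tilde G'=0$ off $\mathcal S$. Almost every $t\in\mathcal S$ is, for some $n$, a non-isolated point of the set $\mathcal S_n=\{s\in\mathcal S:\|u(s)\|_{H^2}\le n\}$. We may also assume that $t$ is a point of differentiability of $\tilde G$, of the integral in $G$, and of $u$ as a curve in $L^2$, with the expected derivatives for the last two. Let $t'\to t$ within $\mathcal S_n$. Then $\Delta u(t')\rightharpoonup\Delta u(t)$ in $L^2$, and so
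\[
\frac{E(u(t'))-E(u(t))}{t'-t}=-\int_M\Big\langle\frac{u(t')-u(t)}{t'-t},\frac{\Delta u(t')+\Delta u(t)}2\Big\rangle
\]
tends to $-\int_M\langle\partial_tu,\Delta u\rangle=-\int_M\langle\partial_tu,\tau(u)\rangle$ at time $t$. Therefore $\tilde G'=0$ almost everywhere, and $G(t_1)=G(t_2)$. This proves the claim.

Every point of $\mathcal I\setminus\mathcal S$ lies in a component of $\mathcal O$ with an endpoint in $\mathcal S\cap\mathcal I$. So $G$ is constant modulo $\kappa$ on $\mathcal I$, which contradicts $t_*\in\mathcal S$.
\end{proof}

\section{A two-point \L ojasiewicz inequality for maps into $S^2$}\label{sec:loj}

From now on $N=S^2$. Topping \cite{T4} and Waldron \cite{W1} bounded the distance from the energy of a map $S^2\to S^2$ to $4\pi\Z$ in terms of its tension. We need a version for two maps that gains the factor $\|U-w\|$. As in their work, the Hopf differential is controlled by the tension. We pair it with $|U-w|^2$ through the duality of $L^{2,\infty}$ and $L^{2,1}$, which Lin and Rivi\`ere \cite{LR} brought into bubbling analysis.

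\begin{proposition}\label{prop:loj}
Given $\Lambda$ and $n_0$, there are $\delta,C>0$ as follows. Let $U,w\in H^2(M,S^2)$ have energy at most $\Lambda$. Let $\rho\le\delta$, and suppose that $w$ is constant on each of at most $n_0$ disjoint discs $B_{5\rho}(x_p)$. If
\[
|U-w|\le\delta\ \text{ outside }\bigcup_pB_\rho(x_p),\qquad \|U-w\|\le\delta\rho,\qquad\rho\|\tau(U)\|\le\delta,
\]
then
\[
\dist\big(E(U)-E(w),4\pi\Z\big)\le C\|U-w\|\big(1+\|\tau(U)\|+\|\tau(w)\|\big).
\]
\end{proposition}

\begin{proof}
Write $\mathcal R=\|U-w\|(1+\|\tau(U)\|+\|\tau(w)\|)$. Let $e(U)\pm H(U)$, with $H(U)\ge0$, be the eigenvalues of the pull-back metric of $U$. On an oriented disc let $J(U)$ be the Jacobian of $U$. Then $J^2=e^2-H^2$, so
\begin{equation}\label{eJ}
0\le e(U)-|J(U)|\le H(U).
\end{equation}

\emph{Step 1: the Hopf differential.} In an isothermal coordinate $\zeta$, the function $\Phi=U_\zeta\cdot U_\zeta$ has modulus comparable to $H(U)$, and $|\Phi_{\bar\zeta}|\le C|\tau(U)||\nabla U|$. The Cauchy kernel lies in $L^{2,\infty}$. Applying Cauchy's formula to $\Phi$ times a cut-off in finitely many charts gives $\|H(U)\|_{L^{2,\infty}}\le C(1+\|\tau(U)\|)$. The same holds for $w$. By Chebyshev's inequality,
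\[
\big\||U-w|^2\big\|_{L^{2,1}}\le C\int_0^4\big|\{|U-w|^2>s\}\big|^{1/2}\,ds\le C\|U-w\| .
\]
Hence
\begin{equation}\label{hopf}
\int_M|U-w|^2\big(H(U)+H(w)\big)\le C\mathcal R .
\end{equation}

\emph{Step 2: an identity.} Let $\psi\in C_c^\infty(-1,1)$ satisfy $\psi\ge0$ and $2\pi\int\psi=1$. Define $\phi$ by
\[
(1-z^2)\phi(z)=\int_{-1}^z(1-4\pi\psi).
\]
The right side vanishes at $z=\pm1$, so $\phi$ is smooth on $[-1,1]$. Put $z=U\cdot w$ and $Y=\phi(z)(w\cdot\nabla U-U\cdot\nabla w)$. Then
\[
\Div Y=\phi'(z)\big(|w\cdot\nabla U|^2-|U\cdot\nabla w|^2\big)+\phi(z)\big(w\cdot\Delta U-U\cdot\Delta w\big).
\]
We have $w\cdot\Delta U=(w-U)\cdot\tau(U)-2z\,e(U)$. The component of $w$ tangent to $S^2$ at $U$ has squared length $1-z^2\le|U-w|^2$, so
\[
\big||w\cdot\nabla U|^2-(1-z^2)e(U)\big|\le|U-w|^2H(U).
\]
The same formulas hold with $U$ and $w$ exchanged, and $(1-z^2)\phi'-2z\phi=1-4\pi\psi$. Integrating $\Div Y$ over $M$ and using \eqref{hopf}, we obtain
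\begin{equation}\label{identity}
\Big|E(U)-E(w)-4\pi\int_M\psi(U\cdot w)\big(e(U)-e(w)\big)\Big|\le C_\psi\mathcal R .
\end{equation}

\emph{Step 3: the choice of $\psi$.} Suppose the proposition fails. Then there are $U_k,w_k,\rho_k$ satisfying the hypotheses with $\delta=1/k$, for which the distance exceeds $k\mathcal R_k$. We pass to a subsequence so that the number of discs is constant, the value $q_{p,k}$ of $w_k$ on the $p$-th disc converges to some $q_p$, and Theorem \ref{thm:bubble} applies to $U_k$ on each disc. In the rest of the proof constants may depend on this subsequence, but not on $k$.

Each bubble is holomorphic or antiholomorphic, so it has finitely many critical values. Consider the numbers $y\cdot q_p$, where $y$ is a point of the set $P$ for the $p$-th disc, or a critical value of a bubble in that disc. There are finitely many, so some closed interval $L\subset(-1,1)$ of positive length contains none of them. Fix $\psi$ supported in $L$.

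By Theorem \ref{thm:bubble}(b) we can fix $R$ so that, for large $k$, the function $\psi_k=\psi(U_k\cdot w_k)$ vanishes outside the bubble regions. In particular $\psi_ke(w_k)=0$. By \eqref{identity}, we reach a contradiction once we show for each bubble region $\mathcal B$ that
\begin{equation}\label{integer}
\dist\Big(\int_{\mathcal B}\psi_k\,e(U_k),\Z\Big)\le C\mathcal R_k .
\end{equation}

\emph{Step 4: proof of \eqref{integer}.} Let $\mathcal B$ correspond to $\omega_i$ and $\Omega_i^R$ in the $p$-th disc, and let $\lambda_k=2\rho_k\lambda_{i,k}$ be its scale in $M$. Orient the disc so that $\omega_i$ is holomorphic. The form $\psi(y\cdot q_{p,k})\,dA(y)$ on $S^2$ has integral one. It is supported in the connected band $\{y:y\cdot q_{p,k}\in L\}$, which misses $U_k(\partial\mathcal B)$. So $\int_{\mathcal B}\psi_kJ(U_k)$ is a mapping degree, and hence an integer.

Let $Z=\{x\in\mathcal B:\psi_k\ne0,\ J(U_k)\le0\}$. Where $\psi_k\neq0$, the quantity $|U_k-w_k|$ is bounded below. So \eqref{eJ} and \eqref{hopf} give
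\begin{equation}\label{eminusJ}
0\le\int_{\mathcal B}\psi_k\big(e(U_k)-J(U_k)\big)\le C\mathcal R_k+C\int_Ze(U_k).
\end{equation}

To bound the last term, work in the coordinates of the bubble. Let $r_k$ solve $\Delta r_k=\tau(U_{i,k})$ in $\Omega_i^{2R}$ with zero boundary values. Then
\[
\|r_k\|_{H^2}\le C\lambda_k\|\tau(U_k)\|\to0 .
\]
By Theorem \ref{thm:bubble}(a), $\Delta(U_{i,k}-r_k)=-|\nabla U_{i,k}|^2U_{i,k}$ is bounded in $L^4(\Omega_i^{2R})$. Hence $U_{i,k}-r_k\to\omega_i$ in $C^1$ on the closure of $\Omega_i^R$, and $U_{i,k}\to\omega_i$ uniformly there.

By the choice of $L$, for large $k$ we have $J(\omega_i)\ge c>0$ wherever $\psi_k\ne0$. It follows that $|\nabla r_k|\ge c'>0$ on $Z$, and so $e(U_{i,k})\le C|\nabla r_k|^2$ on $Z$. Thus
\[
\int_Ze(U_k)\le C\lambda_k^2\|\tau(U_k)\|^2\le C\lambda_k\|\tau(U_k)\| .
\]
Finally, $\omega_i$ is non-constant on $\Omega_i^R$ while $w_k$ is constant on $\mathcal B$. This gives $\lambda_k\le C\|U_k-w_k\|$. The last term of \eqref{eminusJ} is therefore at most $C\mathcal R_k$, which proves \eqref{integer}.
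\end{proof}

\section{H\"older continuity for weak solutions}\label{sec:holder}

In this section $C$ may also depend on $\alpha$ and $\beta$, while $C_*$ may depend on $u$, $f$ and $t_0$. The final step is a form of the hole-filling argument.

\begin{proof}[Proof of Theorem \ref{thm:holder}]
Apply Lemma \ref{lem:curve} at $t=t_0$ with $v_*=v=u(t_0)$. Increase $K$ so that $K\ge\|f\|_{L^\infty L^2}$, and take $h_0$ so small that $c_0\le1$. By \eqref{llg} and Young's inequality,
\begin{equation}\label{coercive}
g\le C\int_M\langle\tau(u),\partial_tu\rangle+CK^2\qquad\text{at almost every time.}
\end{equation}
With the notation \eqref{scales}, put $v^j=v_{h_j}$ and
\[
W_j=2^{-j}+\sum_{i\ge0}2^{-|i-j|}b_i .
\]
Then $c_j\le W_j$ and $\sum_jW_j^2<\infty$. In particular $W_j\to0$.

\emph{Step 1: the local energy of $v^j$.} Let $y_i=v^i-v^{i-1}$. Since $c_i\le2c_{i-1}$, \eqref{allbounds} gives $\|y_i\|\le C\ell_ic_{i-1}$ and $\|\nabla^2y_i\|\le Cc_{i-1}/\ell_i$. By interpolation,
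\begin{equation}\label{increments}
\|\nabla y_i\|\le Cc_{i-1},\qquad\|\nabla y_i\|_{L^4}\le C\ell_i^{-1/2}c_{i-1}.
\end{equation}
Also $\|\nabla v^0\|_{L^4}\le C\ell_0^{-1/2}$ by \eqref{GN}. For $i\le j$ we have $(\ell_j/\ell_i)^{1/2}\le2^{i-j}$. H\"older's inequality now gives, for every $x\in M$,
\begin{equation}\label{local}
\|\nabla v^j\|_{L^2(B_{\ell_j}(x))}\le C\Big(2^{-j}+\sum_{i=1}^j2^{i-j}c_{i-1}\Big)\le CW_j .
\end{equation}

\emph{Step 2: comparison of energies.} Let $j$ be large and $U=u(s_j)$. By \eqref{allbounds}, Lemma \ref{lem:cover} applies to $U$ and $V=v^j$ with $\ell=\ell_j$. It gives disjoint discs $B_{10\rho}(x_p)$ with $\ell_j\le\rho\le C\ell_j$. By \eqref{osc} and \eqref{local}, $v^j$ has oscillation at most $CW_j$ on each of them.

Let $q_p=v^j(x_p)$. Let $\chi_p$ be a cut-off which vanishes on $B_{5\rho}(x_p)$, equals one outside $B_{9\rho}(x_p)$, and satisfies $\rho|\nabla\chi_p|+\rho^2|\nabla^2\chi_p|\le C$. Define
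\[
w=\frac{q_p+\chi_p(v^j-q_p)}{|q_p+\chi_p(v^j-q_p)|}\quad\text{on }B_{10\rho}(x_p),\qquad w=v^j\quad\text{elsewhere}.
\]
On each disc, \eqref{allbounds} and \eqref{local} show that $y=\chi_p(v^j-q_p)$ satisfies
\[
\|y\|_{L^\infty}+\|\nabla y\|_{L^2}+\rho\|\nabla^2y\|_{L^2}\le CW_j .
\]
Hence also $\rho\|\nabla y\|_{L^4}^2\le CW_j^2$, and we obtain
\[
\|w-v^j\|_{L^\infty}+\ell_j^{-1}\|w-v^j\|+\ell_j\|\nabla^2w\|\le CW_j .
\]
Consequently
\begin{equation}\label{flatten}
|E(w)-E(v^j)|=\frac12\Big|\int_M\langle w-v^j,\Delta(w+v^j)\rangle\Big|\le CW_j^2 .
\end{equation}

We have $\|U-w\|\le C\ell_jW_j$ and $1+\|\tau(U)\|+\|\tau(w)\|\le CW_j/\ell_j$. By Lemma \ref{lem:cover}, $|U-w|\le CW_j^{1/2}$ outside the discs $B_\rho(x_p)$. So for large $j$, Proposition \ref{prop:loj} applies with the energy bound $\Lambda+1$ and $n_0\ge\Lambda/\varepsilon_0$ fixed. With \eqref{flatten} it gives an integer $n_j$ such that
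\begin{equation}\label{compare1}
|E(u(s_j))-E(v^j)-4\pi n_j|\le CW_j^2 .
\end{equation}
On the other hand, Theorem \ref{thm:energy} gives an integer $n_j'$ with
\begin{equation}\label{compare2}
E(u(s_j))=E(v)+\int_{s_j}^{t_0}\!\!\int_M\langle\tau(u),\partial_tu\rangle+4\pi n_j' .
\end{equation}
As $j\to\infty$, we have $E(v^j)\to E(v)$, and both $W_j$ and the integral tend to zero. Hence $n_j=n_j'$ for large $j$. Since $E(v^j)\le E(v)$, \eqref{compare1} and \eqref{compare2} show that the integral is at most $CW_j^2$. Now $s_j<t_0-h_{j+1}$ and $K^2h_j\le Cb_j^2$, so \eqref{coercive} gives
\begin{equation}\label{hole}
\sum_{i\ge j}b_i^2\le b_j^2+\int_{s_j}^{t_0}g\le CW_j^2\qquad\text{for all large }j.
\end{equation}

\emph{Step 3: decay.} Put $\Sigma_j=\sum_{i\ge j}W_i^2$. For $i\ge j$ we have
\[
W_i\le2^{j-i}W_j+\sum_{n\ge j}2^{-|i-n|}b_n .
\]
Young's inequality and \eqref{hole} give, for large $j$,
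\[
\Sigma_j\le C\Big(W_j^2+\sum_{n\ge j}b_n^2\Big)\le C_2W_j^2=C_2(\Sigma_j-\Sigma_{j+1}).
\]
Here $C_2>1$ depends only on $M,\Lambda,\alpha,\beta$. Choose $\gamma\in(0,1)$ with $\theta^{2\gamma}\ge1-1/C_2$. Then $\Sigma_j\le C_*h_j^\gamma$ for all $j$.

Since $\int_{t_0-h_j}^{t_0}g=\sum_{i\ge j}b_i^2\le\Sigma_j$, the first estimate of the theorem follows. For the second, \eqref{MYconv} gives $v=v^j+\sum_{i>j}y_i$ in $H^1$. By \eqref{increments} and \eqref{local},
\[
\|\nabla v\|_{L^2(B_{\ell_j}(x))}\le C\sum_{i\ge j}W_i\le C_*\ell_j^\gamma\qquad\text{for all }x\in M .
\]
Morrey's Dirichlet growth theorem now shows that $v\in C^{0,\gamma}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:scale}]
Since $u(t_0)$ is continuous, its rescalings by $\lambda_k$ about $x_k$ have oscillation tending to zero on compact sets. The rescalings of $u(t_k)$ have a non-constant limit. Hence $\|u(t_k)-u(t_0)\|\ge c\lambda_k$ for some $c>0$ and all large $k$. By Theorem \ref{thm:holder} and the Cauchy--Schwarz inequality,
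\[
\|u(t_k)-u(t_0)\|\le\int_{t_k}^{t_0}\|\partial_tu\|\le C_*(t_0-t_k)^{(1+\gamma)/2}.\qedhere
\]
\end{proof}

\end{document}
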